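# Parallel Shortest Paths with Real Weights in Almost-Linear Work and Sublinear Span

Claude

*Autonomous unpublished manuscript*

**Abstract.** For single-source shortest paths (SSSP) with nonnegative real weights, known parallel algorithms pay a polynomial factor in work on sparse graphs to gain a polynomial factor in span. We show that this is unnecessary. For an absolute constant $\varepsilon>0$, we give a randomized, strongly polynomial algorithm for exact SSSP with $m^{1+o(1)}$ work and $O(n^{1-\varepsilon})$ span on every directed graph. The algorithm, *cluster-stepping*, rests on a family of small vertex sets of low overlap that covers all shortest paths avoiding a few pivots.

## 1 Introduction

Let $G=(V,E,w)$ be a directed graph with $n$ vertices, $m\ge n$ edges and nonnegative real weights. The SSSP problem asks for the distances from a source $s$. Dijkstra's algorithm can be run in $\tilde O(m)$ work and $\tilde O(n)$ span. Scaling gives much smaller span for polynomially bounded integer weights, but not for real weights.

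Dong, Gu, Sun and Zhang [DGSZ21] bound the cost of $\rho$-stepping in terms of $k_\rho$, the number of hops in which every vertex reaches its $\rho$ nearest vertices along shortest paths. Their work bound contains $k_n$, which can be $\Theta(n)$. The strongest previous worst-case tradeoff near linear work is due to Hair, Li, Li and Zhang [HLLZ26].

| Algorithm | Work | Span |
|---|---|---|
| $\rho$-stepping [DGSZ21] | $\tilde O(k_nm)$ | $\tilde O(k_nn/\rho)$; undirected $\tilde O(k_\rho n/\rho)$ |
| [SS99], undirected | $\tilde O(m+nt^2)$ | $\tilde O(n/t)$ |
| [KNS26], $t\le n^{1/17}$ | $\tilde O(m+n^{9/5}t^{17/5})$ | $\tilde O(n/t)$ |
| [HLLZ26] | $m^{1+o(1)}+n^{1+o(1)}t^2$ | $\tilde O(n/t)$ |
| **This paper** | $m^{1+o(1)}$ | $O(n^{1-\varepsilon})$ |

When $m=n^{1+o(1)}$, none of the earlier bounds combines almost-linear work with polynomially sublinear span in the worst case, even for undirected graphs.

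**Our approach.** Exact distances to and from a few pivots bound every distance from above and below. These bounds let us prune the graph until no remaining path can be matched by a route through a pivot. We cover all such paths, in advance and for all sources, by a few small clusters. A step of the algorithm then recursively processes, in each cluster, the vertices that no longer depend on anything outside it.

**Our contributions.**

- A construction of *cluster covers* for real-weighted digraphs (Theorem 3.1).
- The cluster-stepping algorithm, which has sublinear span once the covers are built (Theorem 3.2).
- A reduction that builds covers only for small subgraphs, giving the main result (Theorem 3.3).

## 2 Preliminaries

**Computational model.** We use the fork-join work-span model. Reals may be added, subtracted, compared, and multiplied or divided by $O(\log n)$-bit integers at unit cost. Asymptotic notation and "with high probability" (whp) refer to the original $n$, which we assume is large. All randomized guarantees hold whp. Put
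$$K=2^{\lceil\sqrt{\log n}\rceil},\qquad L=\lceil\log\log n\rceil .$$

**Graph notation.** A *path* is a walk with at most $n^2$ edges, possibly none. Splitting a path partitions its vertex sequence into consecutive subpaths; the connecting edges belong to no subpath. We write $\mathrm{vol}(Y)=\sum_{v\in Y}(1+\deg v)$. The *overlap* of a family of sets is the largest number of its sets containing one vertex.

A *class at $r$* is a strongly connected component of the edges of weight at most $r$. Over all $r$, the classes form a tree under inclusion.

A *potential* is a function $\phi$ with $w_\phi(x,y):=w(x,y)+\phi(x)-\phi(y)\ge0$ on every edge. We write $d_\phi(x,y)=d(x,y)+\phi(x)-\phi(y)$. The roundtrip distance $\mathrm{rt}(x,y)=d(x,y)+d(y,x)$ is the same under every potential.

**Scales and bands.** The *scales* of a finite set of positive reals are the intervals $[c_i,2c_i]$, where $c_i$ is the least element outside the earlier scales. A sequence is *rising* if every term is at least half of every earlier term.

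**Lemma 2.1.** For a set of $n^{O(1)}$ positive reals there are $O(\log n)$ ordered collections of intervals, called *bands*, with the following properties. Bands in one collection are disjoint. Every rising sequence $x_1,x_2,\dots$ from the set splits into runs lying in bands of successively later collections, and these bands have lower ends at least $x_1/4$.

*Proof.* Each dyadic interval $[i,j]$ of scale indices gives the band $[c_i/2,2c_j]$. Nonadjacent dyadic intervals of equal length give disjoint bands, so two collections per length suffice. Order them by length.

If $x_1$ has scale index $a$, partition $[a,\infty)$ into dyadic intervals of increasing lengths. Split the sequence according to the interval containing the scale of its running maximum. Each term is at least half that maximum, and $c_a\ge x_1/2$. ∎

**Known primitives.** Dijkstra's algorithm takes near-linear work and $\tilde O(b)$ span on $b$ vertices (see [DGSZ21]). With nonnegative integer weights at most $n^{O(1)}$, exact SSSP takes near-linear work and $\sqrt b\,n^{o(1)}$ span [CF23, RHMGZ23]. Repeating and checking the output makes this hold whp in $n$.

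**Lemma 2.2.** On a real-weighted graph with $b\le n+1$ vertices and size $m'$, the following take $m'n^{o(1)}$ work and $\sqrt b\,n^{o(1)}$ span:

1. reachability, and strongly connected components in topological order;
2. the tree of classes;
3. single-source estimates $\tilde d$ with $d\le\tilde d\le(1+n^{-6})d$.

*Proof.* Part 1 follows from integer SSSP and Schudy's reduction to polylogarithmically many rounds of reachability [Sch08].

For part 2, use Tarjan's recursion [Tar83]. Compute the classes at the median threshold. Edges inside them go to the lower half of the thresholds. The other edges go to the upper half, with the classes contracted. There are $O(\log n)$ rounds of edge-disjoint instances.

For part 3, add zero-weight edges back to the source and apply part 2. This gives the bottleneck distances $\beta(v)$, and $\beta\le d\le n\beta$. For each scale $[c,2c]$ of positive $\beta$-values, form an instance as follows. Delete vertices with $\beta>2nc$ and edges heavier than $2nc$. Merge vertices with $\beta<c/n^9$ into the source. Round the weights up to multiples of $c/n^9$.

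Solve this integer instance and add $c/n^8$. Vertices of the scale receive an upper bound with error at most $2c/n^8$. Each vertex, with its in-edges, occurs unmerged in $O(\log n)$ instances. ∎

**Normalization.** We delete unreachable vertices and contract zero-weight cycles. We add a Hamiltonian cycle whose edges have a weight $w_\infty$ exceeding the sum of all weights. Let $d^*$ be the distances from $s$, and fix a shortest-path tree. Tentative distances $\delta$ start at $w_\infty$, except $\delta(s)=0$, and always satisfy $\delta\ge d^*$.

## 3 Framework

### 3.1 The Cluster Cover Abstraction

We identify a set $H$ of $b$ vertices with its induced subgraph plus a Hamiltonian cycle of $w_\infty$-edges. Write $d$ for distances in $H$. Given a set $A$ of *pivots*, a path $P$ is *pivot-free* if
$$w(P[x,y])<d(x,p)+d(p,y)\qquad\text{for every subpath }P[x,y]\text{ and every }p\in A .$$

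A *cover* of a path by a family of sets is a list of subpaths, called *pieces*, that together contain the path. Each piece is assigned a set containing it. The *size* of the cover is the sum of the sizes of these sets, counted once per piece. Pieces can always be trimmed to be disjoint.

**Theorem 3.1 (Cluster covers).** There are constants $c,\varepsilon_0>0$ and a function $\gamma=o(1)$ with the following property. For $b\ge\sqrt n$, in $\mathrm{vol}(H)n^{o(1)}$ work and $bn^{o(1)}$ span, we can compute $n^{o(1)}$ pivots and $n^{o(1)}$ *clusters* $C\subseteq H$ such that:

- **(C1)** $b/n^{o(1)}\le|C|\le b/K^c$.
- **(C2)** For every $x\ge1$, the clusters of size at least $b/x$ have overlap at most $x^\gamma$.
- **(C3)** Every pivot-free path has a cover by clusters $C_1,C_2,\dots$ with $\sum_i(|C_i|/b)^{1-2\varepsilon_0}\le K^{-c}$.

We may assume $\gamma\ge1/L$. To *preprocess* $H$, we compute its cluster cover and all distances to and from its pivots. We then preprocess its clusters in parallel, stopping at size at most $\sqrt n$.

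### 3.2 The Cluster-Stepping Algorithm

A tree path is *active* for a procedure if its first vertex has $\delta=d^*$ when the procedure starts. The procedure *settles* $Y$ if it makes $\delta=d^*$ on every active tree path inside $Y$.

Let $X=n^{o(1)}$ be a power of two such that all clusters have size at least $b/X$. A cluster has *rank* $j$ if its size is in $(b/2^{j+1},b/2^j]$. Its *period* $t_j$ is the least power of two that is at least $(X/2^j)^{1-\varepsilon_0}$.

> **Algorithm 1.** $\mathrm{Query}(H,Y)$, for a preprocessed $H$ and $Y\subseteq H$.
>
> If $b\le\sqrt n$, run Dijkstra's algorithm in $G[Y]$ from the labels $\delta$ and return.
>
> Otherwise compute the pruned graphs of Lemma 5.1. For each pruned graph $G'$ in turn, mark its vertices unfinished and perform steps $t=0,\dots,t_{\max}$, with $t_{\max}$ from Lemma 5.2:
>
> 1. Join each call $\mathrm{Query}(C,Y_C)$ that began one period of $C$ ago. Write back its improvements to $\delta$, relax the out-edges of $Y_C$ within $Y$, and mark $Y_C$ finished.
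> 2. For each cluster $C$ whose period divides $t$, consider the subgraph of $G'$ induced by the unfinished vertices. Let $Y_C$ be its vertices all of whose ancestors, themselves included, lie in $C$. Fork $\mathrm{Query}(C,Y_C)$ on a private copy of $\delta|_{Y_C}$.

**Theorem 3.2 (Cost of a query).** Preprocessing $H$ takes $\mathrm{vol}(H)n^{o(1)}$ work and $bn^{o(1)}$ span. Afterwards, $\mathrm{Query}(H,Y)$ settles $Y$ in $\mathrm{vol}(Y)n^{o(1)}$ work and $\tilde O(n^{\varepsilon_0/2}b^{1-\varepsilon_0})$ span.

**Theorem 3.3 (Main result).** There is an absolute constant $\varepsilon>0$ such that exact SSSP on directed graphs with nonnegative real weights can be solved whp in $m^{1+o(1)}$ work and $O(n^{1-\varepsilon})$ span, including all preprocessing.

Section 4 proves Theorem 3.1, and Section 5 proves the other two theorems.

## 4 Cluster Cover Construction

For a path $P$ from $u$ to $v$, define its *detour set*
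$$B(P,r)=\{z: d(u,z)+d(z,v)\le w(P)+r\}.$$
The definition is unchanged if we use $d_\phi$ and $w_\phi$. The set can only shrink when we pass to a subpath.

An *$x$-net* is a random sample of $\Theta(x\log n)$ vertices. There are $O(b^3)$ sets $B$ of the form $\{z:d(u,z)+d(z,v)\le r\}$. So whp a net meets every such set of size at least $b/x$, and has $\tilde O(1+x|B|/b)$ vertices in each.

We often use that a path of weight at most $r$ splits greedily into at most $q+1$ subpaths of weight at most $r/q$.

Except where noted, the constructions below consist of $n^{o(1)}$ Dijkstra searches, sorts, and polynomial-time computations on $n^{o(1)}$ objects. They therefore meet the resource bounds of Theorem 3.1.

### 4.1 Useful Results for All Covers

The first lemma is a padded low-diameter decomposition, in the spirit of [BNW22, HJS25, Li25]. We prove it because we need a bound on the overlap at every vertex.

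**Lemma 4.1 (Ordering).** Given a potential $\phi$ and $\theta>0$, we can compute a sequence of *bags* of overlap $O(\log n)$ and $d_\phi$-diameter at most $2\theta\log^4n$. Every path with $w_\phi(P)\le\theta$ splits into subpaths lying in bags of strictly increasing index.

*Proof.* We recurse on induced subgraphs $S$ with weights $w_\phi$. Consider balls of radius $\theta\log^4n$ in $S$. Using $O(\log n)$ samples, classify each vertex as *light*, with a specified in-ball or out-ball of size at most $0.7|S|$, or *heavy*, with both balls larger than $|S|/2$.

While a light vertex remains, draw $j\ge0$ geometrically with parameter $p=1/\log^2n$. In the remaining graph, take its inner ball of radius $j\theta$ and outer ball of radius $(j+1)\theta$, in the specified direction. Whp $j<\log^4n-1$. Recurse on the outer ball and delete the inner ball. The bags of an out-ball go after everything that remains, and those of an in-ball go before. The heavy vertices left at the end form one bag, whose diameter is as claimed.

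A path of weight at most $\theta$ stays in an outer out-ball after first meeting the inner one. The case of in-balls is symmetric. This proves the splitting property.

The recursion has depth $O(\log n)$. Each time a vertex enters an outer ball, it escapes deletion, and so gains a copy, with conditional probability at most $p$. Gaining $t$ copies requires $t$ such events within its first $O(t\log n)$ trials. This has probability $O(p\log n)^t$, so the overlap is $O(\log n)$. Each search explores only its outer ball, giving $\tilde O(\mathrm{vol}(H))$ work and $\tilde O(b)$ span. ∎

A path may return to one set many times. The next lemma lets us pay for that set only once. Put $\Lambda_0=16\cdot8^L\log^4n$, which is polylogarithmic.

**Lemma 4.2 (Repeated visits).** Let $K\le x\le n^{o(1)}$, and let $A'$ be a set of at most $x$ vertices. Let $\mathcal Z$ be a family of overlap $x^{o(1)}$, where each $Z$ carries one of $n^{o(1)}$ labels $(\phi_Z,\theta_Z)$. We can build a family of overlap $x^{o(1)}$ with the following property.

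Suppose $w_\phi(P)\le R$ for some potential $\phi$. Take at most $x$ subpaths of $P$, each of one of two kinds:

- all its vertices are within roundtrip distance $R$ of $A'$; or
- it is assigned to a set $Z\in\mathcal Z$ that contains it and has $\theta_Z\le R$.

Suppose the subpaths assigned to each $Z$ lie in a single subpath of $P$ of $\phi_Z$-weight at most $\theta_Z$. Then the given subpaths have a cover with at most $x^4$ pieces and size
$$\tilde O\Big(\sum_{Z\text{ used}}|Z|+b/x\Big)+x^{o(1)}|B(P,\Lambda_0R)| .$$

*Proof.* Write $B=B(P,\Lambda_0R)$ and $R_l=4\cdot8^lR\log^4n$. Let $A_0$ be $A'$ together with an $x^2$-net. We first cover all vertices of $P$ with $\mathrm{rt}(v,A_0)\le R_0$.

As in [TZ05], sample $A_0\supseteq\dots\supseteq A_L$ at rate $|A_0|^{-1/L}$, and put $A_{L+1}=\emptyset$. For $p\in A_l\setminus A_{l+1}$ let
$$T_p=\{z:\mathrm{rt}(z,p)<\mathrm{rt}(z,A_{l+1})\}.$$
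These sets have overlap $x^{o(1)}$, since each $z$ has a member of $A_{l+1}$ among its $\tilde O(|A_0|^{1/L})$ nearest members of $A_l$, or $A_l$ is that small. For every $p$ and $j$, add the $2^j$ members of $T_p$ nearest to $p$ to the family.

For $v\in P$ with $\mathrm{rt}(v,A_0)\le R_0$, take the largest $l$ with $\mathrm{rt}(v,A_l)\le R_l$, and a nearest $p\in A_l$. Between its first and last visits to the roundtrip ball of radius $R_l$ around $p$, the path stays in the ball of radius $3R_l$. This larger ball lies in $B$. It also lies in $T_p$, because its members are more than $8R_l-4R_l$ from $A_{l+1}$. So a set of at most twice its size covers this piece. We use one piece per $p$. The total size is $x^{o(1)}|B|$, and the number of pieces is at most $|A_0\cap B|=\tilde O(x+x^2|B|/b)$.

Now put $\sigma=b/x^2$. For each $Z$, take the bags of Lemma 4.1 for its label, and drop those larger than $\sigma$. If $\theta_Z\le R$, the vertices of a dropped bag are within roundtrip distance $R_0$ of the net, so those on $P$ are already covered. Intersect the other bags with $Z$. Merge consecutive ones into $1+\tilde O(|Z|/\sigma)$ chunks of size at most $2\sigma$, and add the chunks to the family.

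After trimming, $\tilde O(x+x^2|B|/b)$ disjoint subpaths remain uncovered. Along those assigned to $Z$, the chunk index never decreases. Splitting at chunk changes therefore adds at most one piece per chunk. Each piece costs at most $2\sigma$, which gives the bound. ∎

Make a $K$-net $A^\circ$ part of the pivot set. Let $\Phi$ consist of the potentials $d(q,\cdot)$ and $-d(\cdot,q)$ for $q\in A^\circ$. A *segment* is a triple $(P,\phi,r)$ with $P$ pivot-free, $\phi\in\Phi$, $r>0$ and $w_\phi(P)\le r$. Its *mass* is $|B(P,r)|$.

**Lemma 4.3 (Initial segments).** We can list triples $(\phi,r,S)$, whose sets $S$ have overlap $\tilde O(K^2)$, with the following property. Every pivot-free path splits into $O(\log n)$ subpaths $P'$ such that, for some listed triple, $P'\subseteq S$ and $(P',\phi,r)$ is a segment of mass at most $b/K$.

*Proof.* For each $\phi$, form the bands of the positive values $d_\phi(x,p)$ and $d_\phi(p,x)$, over $x\in H$ and $p\in A^\circ$. A band with lower end $\alpha$ gives the triple $(\phi,\alpha/3,S)$, where $S$ consists of the vertices $x$ having a value in the band. The overlap is $\tilde O(K^2)$.

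Let $P$ run from $u$ to $v$, and write $\pi(x)=w(P[u,x])$. With minima over $A^\circ$, put
$$e(x)=\min_p\{\pi(x)+d(x,p)-d(u,p)\},\qquad f(x)=\min_p\{d(u,p)+d(p,x)-\pi(x)\}.$$
Along $P$, the function $e\ge0$ is nondecreasing and $f>0$ is nonincreasing. Moreover,
$$d(x,p)+d(p,y)-w(P[x,y])\ge e(x)+f(y).$$

Split $P$ into the prefix where $e<f$, ending at $y_0$, and the remaining suffix, starting at $x_0$. If $q$ attains $e(y_0)$, the prefix has weight $e(y_0)<f(y_0)$ under $-d(\cdot,q)$. If $q$ attains $f(x_0)$, the suffix has weight at most $f(x_0)\le e(x_0)$ under $d(q,\cdot)$. Thus each part has some $\phi$ and $r>0$ such that its $\phi$-weight is at most $r$, while every detour through $A^\circ$ adds at least $r$.

Split further into $O(1)$ subpaths of weight at most $r/100$, and rename one of them $P[u,v]$. Let $A^+=\{p\in A^\circ:d_\phi(u,p)\ge r/2\}$. Every other $p\in A^\circ$ has $d_\phi(p,v)\ge r/2$. Define
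$$R(x)=\min\Big\{\min_{p\in A^+}d_\phi(x,p),\ \min_{p\in A^\circ\setminus A^+}d_\phi(p,x)\Big\}.$$
On this subpath $R\ge0.49r$. Also $R(z)\ge\min\{R(x),R(y)\}-r/100$ whenever $z$ lies between $x$ and $y$. So $R$ is rising from each end towards its maximum.

Lemma 2.1 splits the subpath into $O(\log n)$ runs, each with its $R$-values in one band of lower end $\alpha\ge r/9$. A run $P[x,y]$ has weight at most $\alpha/3$, and $d_\phi(x,p)+d_\phi(p,y)\ge\alpha$ for all $p\in A^\circ$. Hence $B(P[x,y],\alpha/3)$ misses the net. ∎

### 4.2 Reducing the Mass

Fix a sufficiently large polylogarithmic $\Lambda$. The next lemma handles all potentials with one family of small overlap.

**Lemma 4.4.** Let $K\le M\le n^{o(1)}$ be a power of two. We can add $M^{O(1)}$ pivots and build a family of overlap $M^{o(1)}$ with the following property. Every segment $(P,\phi,r)$ of mass $\mu\le b/2$ is a union of $M^{O(1)}$ subpaths. Some are *leftover* segments $(P',\phi,r/\Lambda)$, of total mass $\tilde O(b/M)$. The others are the pieces of a cover of size $M^{o(1)}(\mu+b/M)$.

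*Proof.* Put $r_1=r/\Lambda$. At a polylogarithmic cost, we may assume $w_\phi(P)\le r_1$. Let $P$ run from $u$ to $v$.

**Step 1: Rounding the radius.** Take an $M$-net. Let $x$ be the first vertex for which $B(P[u,x],r_1)$ contains a net vertex $p$. Let $y$ be the last vertex for which $B(P[y,v],r_1)$ contains a net vertex $p'$. The parts before $x$ and after $y$ are leftovers of mass at most $b/M$ each. We are done if they exhaust $P$ or if $x$ does not exist. Otherwise put $Q=P[x,y]$.

Let $h(z)=d_\phi(p,z)+d_\phi(z,p')$. Each of $d_\phi(u,p)$, $d_\phi(p,x)$, $d_\phi(y,p')$, $d_\phi(p',v)$ is at most $2r_1$. In particular $\{h\le r/2\}\subseteq B(P,r)$.

Among the values of $h$ at ranks $\lceil ib/M\rceil$, let $h^*$ be the least one exceeding $r/2$. Put $\theta=2h^*/\Lambda>r_1$. Every member of $B^*:=B(Q,\Lambda\theta/4)$ has $h\le h^*/2+5r_1<h^*$. Thus
$$w_\phi(Q)\le\theta,\qquad |B^*|\le\mu+2b/M. \tag{1}$$
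The *type* $(\phi,\theta)$ comes from a list of $\tilde O(M^4)$ types that does not depend on $P$.

**Step 2: Chains and windows.** Put $N=M^{300}$, $\ell=N/M$, $\rho_l=13\cdot5^l\log\ell$ and $\rho=\rho_{L+1}$. Add an $N$-net $A'$ to the pivots.

For a fixed type $(\phi,\theta)$, write $p\to p'$ if $d_\phi(p,p')\le5\theta$ and $d_\phi(p',p)>20\rho\theta$. A *chain* is a sequence $a_0,\dots,a_\ell$ in $A'$ with $a_{i2^j}\to a_{(i+1)2^j}$ whenever both indices are in range. For $i<j$, the triangle inequality gives
$$d_\phi(a_i,a_j)\le10\theta\log\ell,\qquad d_\phi(a_j,a_i)\ge d_\phi(a_{i+1},a_i)-d_\phi(a_{i+1},a_j)>19\rho\theta .$$
In particular, the elements of a chain are distinct. A chain can be found, if one exists, by dynamic programming over pairs of endpoints and doubling lengths. Take a maximal family of disjoint chains for each type. There are $\tilde O(M)$ chains per type, and at most $T=M^6$ in all.

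Cut every chain into $k=\ell/M+1$ *windows* of at most $M$ consecutive pivots. For a window $W$ of type $(\phi,\theta)$ with first pivot $a$ and last pivot $a'$, define
$$W^l=\{z:d_\phi(a,z)\le\rho_l\theta\text{ and }d_\phi(z,a')\le\rho_l\theta\},\qquad 0\le l\le L+1 .$$
If $W_1$ precedes $W_2$ in a chain, $x\in W_1^{L+1}$ and $y\in W_2^{L+1}$, then
$$d_\phi(x,y)\le3\rho\theta,\qquad d_\phi(y,x)>17\rho\theta. \tag{2}$$
Two windows *touch* if their sets $W^{L+1}$ intersect. By (2), distinct windows of one chain never touch.

**Step 3: Linking windows that run in the same direction.** The touching pairs of two chains form a $k\times k$ zero-one matrix. We claim that it avoids the patterns 132 and 213.

Suppose $x,y,z$ lie in three windows of the first chain in this order, and in three windows of the second in the order $x,z,y$. Let the radii of the chains be $\theta$ and $\theta'$. By (2), and because potentials cancel,
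$$d(x,y)+d(y,z)\le d(x,z)+6\rho\theta,\qquad d(x,z)+d(z,y)\le d(x,y)+6\rho\theta' .$$
Adding gives $\mathrm{rt}(y,z)\le12\rho\max\{\theta,\theta'\}$. This contradicts (2) for the chain of larger radius. The order $y,x,z$ gives the same contradiction for $\mathrm{rt}(x,y)$.

A $k\times k$ matrix avoiding a fixed permutation pattern has $O(k)$ ones [MT04]. Discard every window that touches more than $T^2$ windows of some chain. This discards $O(k)$ windows in total. By König's edge-coloring theorem, the remaining touching pairs of two chains split into $T^2$ matchings.

Each matching is a permutation avoiding 132 and 213. The entries before its largest entry are increasing, and they exceed all entries after it. By induction, it consists of increasing runs, each entirely above the next. *Link* two windows if their pair belongs to a run of length at least $\lambda=T^{11}$.

Fix three chains and one matching for each pair of them. Consider the triples of windows that are matched in all three matchings but have no link. Order them along the first chain. The second coordinates have no increasing subsequence of length $\lambda$, since it would lie in one run. By the Erdős–Szekeres theorem, a $1/\lambda$ fraction of them is decreasing. Within that subsequence, a $1/\lambda$ fraction is also decreasing in the third coordinate. The second and third coordinates of these triples are ordered alike, so there are fewer than $\lambda$ of them.

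Thus there are at most $\lambda^3$ such triples for each choice, and at most $T^9\lambda^3=T^{42}\le k$ in all. Discard one window from each, and drop all links to discarded windows. We obtain:

> $(*)$ Among any three remaining windows that touch pairwise, two are linked.

A *route* is a composition of at most three matchings, each restricted to its links. We allow the identity. At most $2T^9$ routes start at any chain. The links of one matching form at most $k/\lambda$ increasing maps, with domains in disjoint intervals and ranges in disjoint intervals. Under composition the numbers of such maps at most add. So every route is a union of at most $3k/\lambda$ increasing maps.

**Step 4: The family.** Put $\Gamma=(Tk)^{1/L}=M^{o(1)}$. Give each remaining window a random level in $\{0,\dots,L\}$, promoting it from each level to the next with probability $1/\Gamma$.

A window $W'$ *overrides* $W$ if they are linked, $W'$ has higher level, and its radius is no larger. For $W$ of type $(\phi,\theta)$ and level $l$, define
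$$Z_W=W^{l+1}\setminus\bigcup_{W'\text{ overrides }W}(W')^{l+1},$$
with label $(\phi,4\rho\theta)$.

These sets have overlap $\tilde O(\Gamma)$. To see this, fix a vertex $z$ and $l<L$. List by radius the windows of level at least $l$ with $z\in W^{l+1}$. Whp, every listed window with at least $\Gamma\log^2n$ earlier linked windows has one of them promoted. If its own level is $l$, it then loses $z$. The other listed windows can be greedily colored with $\tilde O(\Gamma)$ colors so that linked windows differ. By $(*)$, each color occurs at most twice. Finally, whp only $O(\log n)$ windows reach level $L$.

**Step 5: Assigning parts of $Q$ to windows.** From now on $(\phi,\theta)$ is the type of $Q$. Scan $Q$ as follows. Take the shortest prefix of the unscanned part whose detour set at radius $\theta$ contains some $p_i\in A'$, and call it *block $i$*. Then skip up to and including the last vertex $z$ with $d_\phi(z,p_i)\le21\rho\theta$, if one comes later. Repeat. The final remainder misses $A'$ and is a leftover of mass at most $b/N$.

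The distance from the start of block $i$ to $p_i$ is at most $2\theta$, and so is the distance from $p_i$ to its end. It follows that $p_i\to p_j$ for all $i<j$. It also follows that skipped vertices are within roundtrip distance $R:=22\rho\theta$ of $A'$. By maximality, all but at most $\ell$ of the $p_i$ lie in chains of this type.

For a window $W$ of this type, its *portion* is the part of $Q$ strictly between the first and last blocks whose pivots belong to $W$. The portion lies in $W^0$. By (2), the portions of one chain appear along $Q$ in chain order.

For every increasing map $g$ of every route, and every $l\le L$, consider the windows $W$ whose portion meets $g(W)^l$. Call the first and last of them *bad*. There are $O(T\cdot T^9\cdot Lk/\lambda)=O(k)$ bad windows.

Give up each block whose pivot lies in no chain, or in a discarded or bad window. Also give up the first and last block of each window. These are $\tilde O(N/M)$ blocks. Without its last vertex, each is a leftover of mass at most $b/N$. We cover the last vertices by singletons, which we add to the family. It remains to cover the skipped vertices and the portions of windows that are neither discarded nor bad.

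**Step 6: Covering the portions.** Let $W$ be such a window. Suppose its portion meets $(W')^l$, where $l\le L$ and $W'=g(W)$ for an increasing map $g$ of a route. Suppose also that the type $(\phi',\theta')$ of $W'$ has $\theta'\le\theta$.

Since $W$ is not bad, there are windows $W_-<W'<W_+$ in the chain of $W'$, a vertex $x\in W_-^l$ on $Q$ before the portion, and a vertex $y\in W_+^l$ after it. For a pivot $a$ of $W'$, pivot-freeness gives
$$w_{\phi'}(Q[x,y])<d_{\phi'}(x,a)+d_{\phi'}(a,y)\le4\rho_l\theta'. \tag{3}$$
Two facts follow.

- **(a)** By (3), the part of the portion from its first to its last visit to $(W')^l$ lies in $(W')^{l+1}$.
- **(b)** By (2), $(W')^{L+1}\subseteq B(Q[x,y],6\rho\theta')\subseteq B^*$.

Split the portion at the ends of all the subpaths in (a). This gives $O(LT^9)$ *atoms*. We claim that each atom lies in $Z_{W'}$ for some $W'$ as above.

Start at $W$. Maintain a current window, of some level $l$, whose $(l+1)$-set contains the atom. If its set $Z$ does not contain the atom, then some vertex $z$ of the atom lies in $(W')^{l+1}$ for an overriding $W'$.

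The windows visited so far, together with $W'$, all touch at $z$ and are connected by links. A shortest link path among them from $W$ to $W'$ has at most three edges. Otherwise its first, third and fifth windows would violate $(*)$. So a route takes $W$ to $W'$, and (a) puts the whole atom in $(W')^{l+2}$. Move to $W'$. The level increases, so the invariant holds and the process ends. This proves the claim.

For each used set $Z_{W'}$, take the earliest $x$ and the latest $y$ over all its uses. The computation in (3) shows that its atoms lie in one subpath of $\phi'$-weight at most $4\rho\theta'$. By (b), the distinct used sets have total size $\tilde O(\Gamma)|B^*|$.

There are at most $M^{400}$ atoms and skipped subpaths. Apply Lemma 4.2 with parameter $M^{400}$. For large $\Lambda$ we have $\Lambda_0R\le\Lambda\theta/4$, so (1) gives the stated size. ∎

### 4.3 Covers for a Single Potential

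With one potential and one radius, no leftovers are needed.

**Lemma 4.5.** Given $K\le M\le n^{o(1)}$ and a triple $(\phi,r,S)$, we can build a family of subsets of $S$ of overlap $M^{o(1)}$ with the following property. Every segment $(P,\phi,r)$ of mass $\mu$ inside $S$ has a cover with $M^{O(1)}$ pieces and size $M^{o(1)}(\mu+b/M)$.

*Proof.* As before, assume $w_\phi(P)\le\theta:=r/\Lambda$. We build a family of overlap $\tilde O(1)$ that covers $P$ with at most $M^{30}$ pieces, such that the *distinct* sets used have total size $\tilde O(\mu+b/M)$. We then apply Lemma 4.2, with every label equal to $(\phi,\theta)$, and intersect the resulting sets with $S$.

**Slabs.** Put
$$y=b/M^{12},\qquad \sigma=y/M^3,\qquad \eta=\theta/M^{11},\qquad \Delta=M^9\eta .$$
Intersect the bags of Lemma 4.1 with $S$. Add those larger than $y$ to the family. If $P$ meets one, it lies in $B(P,r)$. Merge consecutive smaller bags into $\tilde O(M^{12})$ *slabs* of size at most $2y$, and add the slabs too.

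The path splits into at most one subpath per large bag or slab. At most $M^{11}$ subpaths have weight above $\eta$, and their slabs have total size at most $2b/M$.

It now suffices to handle a subpath $Q$ of weight at most $\eta$ in a slab $Y$. We will use $O(M^8)$ pieces and distinct sets of total size $\tilde O(|B(P,r)\cap Y|+y/M)$. For the rest of the proof, $d$ denotes $w_\phi$-distance in $H[Y]$.

**Peeling.** Start with $F=Y$, and repeat the following round. Put $U_0=F$. For $i=0,\dots,2M-1$, let $\nu_i(v,t)$ estimate $|\{z\in U_i:d(z,v)\le t\}|$ with error less than $\sigma/2$, using $\tilde O(M^6)$ fresh samples. Define
$$U_{i+1}=\{v\in U_i:\nu_i(v,\Delta-i\eta)>(2i+2)\sigma\}.$$
If $U_{2M}$ is empty, stop.

Otherwise choose $z_M\in U_{2M}$, and find $z_{M-1},\dots,z_0$ as follows. At least $\sigma$ vertices of $U_{2i-1}$ reach $z_i\in U_{2i}$ within distance $\Delta$. Each of them is reached within $\Delta$ from at least $\sigma$ vertices of $U_{2i-2}$. So a sample of $\tilde O(M^3)$ vertices of $U_{2i-2}$ contains a $z_{i-1}$ for which
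$$I_i(t)=\{v\in F:d(z_{i-1},v)\le t,\ d(v,z_i)\le t\}$$
has $|I_i(\Delta)|\ge y/M^7$. In particular $d(z_{i-1},z_i)\le2\Delta$.

Among the radii $t=\Delta+j\eta$ with $0\le j<M^9$, choose uniformly from the half with the smallest shells $I_i(t+\eta)\setminus I_i(t)$. Put $I_i=I_i(t)$ and $O_i=I_i(t+\eta)$. Then $|O_i|\le2|I_i|$.

If $O_i$ meets $O_j$ for some $j\ge i+2$, then $d(z_{i+1},z_i)\le3M\Delta$. In this case keep only the index $i+1$. Otherwise keep $\Omega(M/\log n)$ even indices whose sets $O_i$ have sizes within a factor of two. Add the kept $O_i$ to the family, and delete the kept $I_i$ from $F$. This ends the round.

There are at most $2M^7$ rounds. A vertex is deleted only once, and falls in each shell with conditional probability at most $2/M^9$. So the sets $O_i$ have overlap $O(\log n)$.

**Deleted vertices.** For each kept $I_i$, take the subpath of $Q$ between its first and last visits to $I_i$. Split $Q$ at the ends of all these subpaths. Assign each resulting piece to a subpath containing it, if there is one, choosing the earliest round. The piece avoids all earlier deletions and $Q$ has weight at most $\eta$, so the piece lies in the corresponding $O_i$.

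Suppose $Q$ meets $I_i,I_j,I_l$ of one round, with $i<j<l$. Every vertex of $O_j$ is then reached from $Q$, and reaches $Q$, within distance $O(M\Delta)=o(\theta)$. Hence $O_j\subseteq B(P,r)$. The same holds for a used set that was kept alone, since its diameter is $O(M\Delta)$.

The two extreme used sets of any other round have size $O(\log n/M)$ times the number of vertices deleted in that round. They contribute $\tilde O(y/M)$ in total.

**Undeleted vertices.** In the last round, define
$$S_i=\{v\in U_i:\nu_i(v,\Delta-(i+1)\eta)\le(2i+3)\sigma\}.$$
The error bounds imply two facts. First, $S_i\cap U_{i+2}=\emptyset$, so these sets have overlap at most two. Second, if $v\in U_i\setminus U_{i+1}$ is on $Q$, then every earlier vertex of $Q$ in $U_i$ lies in $S_i$.

Scan the vertices of $Q$ in $F$ backwards. Start a new group whenever the index $i$ with $v\in U_i\setminus U_{i+1}$ reaches a new minimum. There are at most $2M$ groups, each inside one $S_i$.

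For each $i$, sample $S_i=A_0\supseteq A_1\supseteq\cdots$ at rate $1/2$ until the sample is empty. For $p\in A_l$, add the set
$$\{v\in S_i:d(v,p)\le(l+1)\eta<d(v,A_{l+1})\}.$$
It has size $O(M\sigma)$ because $p\in S_i$. It lies in the Thorup–Zwick cluster $\{v\in Y:d(v,p)<d(v,A_{l+1})\}$. These clusters have overlap $\tilde O(1)$ and are closed along shortest paths to their centers. Pruned Dijkstra searches therefore find them all in $\tilde O(\mathrm{vol}(Y))$ work and $\tilde O(|Y|)$ span.

Within a group, let $l(v)$ be the largest $l$ with $d(v,A_l)\le l\eta$. Scan backwards, and start a subgroup whenever $l(v)$ reaches a new maximum. The subgroup started at $v$ lies in the set of the member of $A_{l(v)}$ nearest to $v$. In all we use $\tilde O(M)$ sets, of total size $\tilde O(M^2\sigma)=\tilde O(y/M)$. ∎

### 4.4 Proof of Theorem 3.1

Let $M^{C_0}$ bound the number of subpaths in Lemmas 4.4 and 4.5, for an integer $C_0$. Put
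$$C_1=2C_0+2,\qquad c_1=\frac1{4C_1},\qquad M_0=K,\qquad M_{i+1}=M_i^{C_1},\qquad i^*=\lceil\log\log\log n\rceil .$$
Then $M_*:=M_{i^*}$ satisfies both $M_*=n^{o(1)}$ and $K=M_*^{o(1)}$.

Stage $i<i^*$ uses Lemma 4.4 with parameter $M_i$. Stage $i^*$ considers each triple $(\phi,r,S)$ of Lemma 4.3. If $|S|\le b/M_*$, it adds $S$ itself. For the other $\tilde O(K^2M_*)$ triples, it applies Lemma 4.5 to $(\phi,r/\Lambda^{i^*},S)$ with parameter $M_*$. The overlap of this last stage is $\tilde O(K^2)M_*^{o(1)}$. So every stage $i$ has overlap $M_i^{o(1)}$, uniformly in $i$.

Split a pivot-free path by Lemma 4.3, and pass the leftovers of each stage to the next. By induction, stage $i$ receives at most $\sqrt{M_i}$ segments, of total mass at most $bM_i^{-1/(3C_1)}$. Indeed, it passes on at most $M_i^{C_0+1/2}\le\sqrt{M_{i+1}}$ segments, of total mass $\tilde O(b/\sqrt{M_i})\le bM_i^{-1/3}$.

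Stage $i$ therefore uses at most $M_i^{C_1}$ pieces, of total size at most $bM_i^{-c_1}$. We delete all larger sets from its family, since they are never used. Put $\varepsilon_0=c_1/(8C_1)$. By Hölder's inequality, the stage contributes at most
$$M_i^{2\varepsilon_0C_1}\,M_i^{-c_1(1-2\varepsilon_0)}\le M_i^{-c_1/2}$$
to the sum in (C3).

Finally, merge the sets smaller than $bM_*^{-4C_1}$ into unions between that size and twice that size, padding the last union. This adds $O(M_*^{-C_1})$ to the sum. Now (C1) and (C3) hold with $c=c_1/3$. Clusters of size at least $b/x$ come only from stages with $M_i\le x^{1/c_1}$, which gives (C2). Together, (C1) and (C2) bound the number of clusters by $n^{o(1)}$. ∎

## 5 Analysis of Cluster-Stepping

### 5.1 Pruning

**Lemma 5.1.** In $\mathrm{vol}(Y)n^{o(1)}$ work and $\sqrt b\,n^{o(1)}$ span, we can lower $\delta$ and compute $O(\log n)$ subgraphs $G_0,G_1,\dots$ of $G[Y]$ such that:

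1. Every path in every $G_i$ is pivot-free.
2. Every active tree path in $Y$ splits into subpaths of graphs $G_i$ with increasing $i$, followed by a suffix on which already $\delta=d^*$.

*Proof.* For each pivot put $D(p)=\min_{y\in Y}\{\delta(y)+d(y,p)\}$. Define the potentials
$$\phi^+(v)=\min_p\{D(p)+d(p,v)\},\qquad\phi^-(v)=\max_p\{D(p)-d(v,p)\},$$
and the gap $g=\phi^+-\phi^-$. On $Y$ we have $\phi^+\ge d^*$ and $\phi^-\le\delta$.

Attach a source to each $y\in Y$ by an edge of weight $\delta(y)-\phi^-(y)$, and give $G[Y]$ the weights $w_{\phi^-}$. Let $e$ be the resulting distances, and compute estimates $\tilde e$ by Lemma 2.2. Then lower $\delta$ to $\min\{\delta,\phi^+\}$ on $Y$.

The graph $G_0$ has the vertices with $\tilde e(v)<(1-\frac1{20n^2})g(v)$. Its edges are those with
$$\tilde e(x)+w_{\phi^-}(x,y)\le(1+n^{-6})\tilde e(y).$$
Next form the bands of the positive values of $g$. For a band with lower end $\alpha$, take the vertices whose gap lies in the band, and the edges between them with $w_{\phi^+}<\alpha/n^2$. For $i\ge1$, let $G_i$ be the disjoint union of these graphs over the $i$th collection of bands.

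A path from $x$ to $y$ in $G_0$ has $\phi^-$-weight at most $(1+n^{-6})^{n^2}\tilde e(y)<g(y)$. In any other $G_i$, it has $\phi^+$-weight less than $g(x)$. In both cases its original weight is less than
$$\phi^+(y)-\phi^-(x)\le d(x,p)+d(p,y)$$
for every pivot $p$. This proves part 1.

On an active tree path, $e=d^*-\phi^-$ is nondecreasing and $f:=\phi^+-d^*$ is nonincreasing. The vertices with $f=0$ form a suffix whose labels are now exact. On the rest, $g=e+f>0$. The edges of the path satisfy the edge condition of $G_0$, so the path lies in $G_0$ up to its first vertex $x_0\notin G_0$.

At that vertex, $f(x_0)\le g(x_0)/(10n^2)$. From there on $f\le e$, so $g(y)\ge e(x)\ge g(x)/2$ for $x$ before $y$. Thus $g$ is rising. Every remaining edge has $\phi^+$-weight at most $f(x_0)$, which is less than $\alpha/n^2$ whenever $\alpha\ge g(x_0)/4$. Lemma 2.1 gives part 2. ∎

### 5.2 Number of Steps and Query Cost

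**Lemma 5.2 (Number of steps).** All vertices of a pruned graph are finished within $t_{\max}=\tilde O(X^{1-\varepsilon_0}K^{-c})$ steps.

*Proof.* By (C2), a vertex lies in at most $\kappa_j=2^{(j+1)\gamma}$ clusters of rank $j$. Put
$$q_j=2\kappa_jt_j=O\big(X^{1-\varepsilon_0}2^{-j(1-2\varepsilon_0)}\big).$$
By (C1) and (C3), there is $Z=O(X^{1-\varepsilon_0}K^{-c})$ such that every $q_j\le Z$, and every pivot-free path has a cover with ranks $j_1,\dots,j_z$ satisfying $\sum_iq_{j_i}\le Z$.

Suppose $v\in C$ is unfinished at step $t\ge2t_j$, where $C$ has rank $j$. Then $v$ was excluded from the last completed call on $C$. So $G'$ has a simple path to $v$ from a vertex outside $C$ that was unfinished at step $t-2t_j$. We call passing to that vertex and time a *move*.

A *$j$-round* lists the rank-$j$ clusters containing the current vertex. For each in turn, it makes a move if the current vertex is still in that cluster. The round goes back at most $q_j$ steps, and the subpath it traces lies in no cluster of rank $j$.

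Let $J=O(\log n)$ be the number of ranks, and suppose a vertex is unfinished after step $5JZ$. Give the $i$th $j$-round the label $iq_j$. Starting from that vertex, play all rounds with labels at most $5Z$, in order of label. They go back at most $5JZ$ steps. They make $n^{o(1)}$ moves, so they trace a path of $G'$ with at most $n^2$ edges. This path is pivot-free; take a cover as above, with disjoint pieces.

The rounds contained in piece $i$ are consecutive, and none is a $j_i$-round. Their labels therefore span at most $q_{j_i}$. Fewer than $z$ rounds cross between pieces. Consecutive labels differ by at most $q_{\min}=\min_jq_j$. So the last label is at most $\sum_iq_{j_i}+2zq_{\min}\le3Z$. But it is at least $5Z-q_{\min}\ge4Z$, a contradiction. Take $t_{\max}$ to be the least power of two above $5JZ$. ∎

*Proof of Theorem 3.2.* **Correctness.** Consider a tree path in $G'$ that is active when the processing of $G'$ begins. We show inductively that its vertices are exact when they finish. If $v\in Y_C$, the maximal unfinished subpath ending at $v$ also lies in $Y_C$. Its first vertex is exact, because it either starts the tree path or follows a finished vertex. The recursive call therefore makes $v$ exact. Lemmas 5.1 and 5.2 now show that $Y$ is settled.

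**Span.** Let $F(b)=n^{\varepsilon_0/2}b^{1-\varepsilon_0}\log^an$. Choose the constant $a$ so that $F$ bounds the span of Dijkstra's algorithm for $b\le\sqrt n$. Put $\tau=F(b/X)$. By induction, a call of rank $j$ has span at most $t_j\tau$.

A step needs one reachability computation per cluster, of span $\sqrt b\,n^{o(1)}\le\tau$. Calls occupy dyadic intervals of steps, so their forks and joins are properly nested. Each pruned graph thus takes $O(t_{\max}\tau)$ span. The total is $\tilde O(K^{-c})F(b)\le F(b)$.

**Work.** A call does $\mathrm{vol}(Y)n^{o(1)}$ work outside its recursive calls. For each pruned graph, a vertex is sent to each cluster at most once. By induction, it takes part in at most $b^{2\gamma}$ calls, because
$$1+O(\log n)\sum_{j:\,2^{j+1}>K^c}2^{(j+1)\gamma}(b/2^j)^{2\gamma}\le1+\tilde O(K^{-c\gamma})\,b^{2\gamma}\le b^{2\gamma}.$$
The same recurrence bounds the number of preprocessed clusters containing a vertex. Since $b^{2\gamma}=n^{o(1)}$, both work bounds follow. The preprocessing span is a geometric sum. ∎

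### 5.3 Removing the Preprocessing Bottleneck

Preprocessing all of $G$ would take linear span. We instead preprocess many smaller sets in parallel.

Compute the tree of classes of $G$. Two vertices of a class at $r$ are at distance at most $nr$. A *cell of radius $r$* is a subset of one class at $r$ that is also a union of classes at $r/n^3$. The set $V$ is a cell of radius $w_\infty$.

A *plan* for a set $Y$ is a sequence of subsets through which every active tree path in $Y$ passes in order. To settle $Y$, it suffices to settle these subsets in turn, relaxing out-edges after each. Merging consecutive subsets preserves a plan. The following two plans each take $\mathrm{vol}(Y)n^{o(1)}$ work and $n^{1/2+o(1)}$ span.

**Lemma 5.3.** A cell $Y$ of radius $r$ has a plan that partitions it into cells of radius at most $r/n^3$.

*Proof.* Cap the labels on $Y$ at $\min_Y\delta+nr$; they remain upper bounds. Let $D$ be the distances in $G[Y]$ starting from these labels. Put $\xi=r/n^5$. Applying Lemma 2.2 after subtracting $\min_Y\delta$ gives estimates $D\le a\le D+\xi$.

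Keep the edges with $a(x)+w(x,y)\le a(y)+3\xi$, and output their strongly connected components in topological order. All edges of active tree paths are kept, so this is a plan.

A simple cycle of kept edges has weight at most $3n\xi$, so each component lies in a class at $3n\xi$. Edges of weight at most $\xi/n$ inside a class at $\xi/n$ are kept, so each component is a union of such classes. It is therefore a cell of radius $3n\xi\le r/n^3$. ∎

**Lemma 5.4.** A cell $Y$ with $|Y|>K$ has a plan of cells, one of which is called the *core*, such that:

- all other cells have size less than $|Y|/K$;
- Lemma 5.3 splits the core into cells of size at most $(1-1/K)|Y|$;
- after this split, each vertex lies either in exactly one cell, or in $O(\log n)$ cells that all have size less than $|Y|/K$.

*Proof.* Let $Y$ have radius $r$. Let $r_0>0$ be the least threshold at which a class contains more than $(1-1/K)|Y|$ vertices of $Y$. The median $h$ of $Y$ in the leaf order of the class tree lies in that class. Let $\lambda(v)$ be the least threshold at least $r_0$ at which $v$ and $h$ share a class.

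For each scale $[c,2c]$ of the values $\lambda(v)$, $v\in Y$, put
$$Y_c=\{v\in Y:c\le\lambda(v)\le2nc\}.$$
This is a cell of radius $\min\{2nc,r\}$. List these cells by decreasing $c$ down to the core $Y_{r_0}$, and then by increasing $c$.

If $x,y,z$ appear in this order on a shortest path, then $\lambda(y)\le n\max\{\lambda(x),\lambda(z)\}$. Indeed, the right side bounds the distance from $x$ to $z$, and hence every edge between them. So before the path attains its minimum of $\lambda$, each vertex lies in the cell for the scale of the running minimum. The rest of the path is symmetric. Thus the list is a plan.

The cells other than the core avoid the class of $h$ at $r_0$, so they are small. The parts of the core have radius less than $r_0$, so minimality of $r_0$ bounds their size. A vertex with $\lambda(v)=r_0$ lies only in the core. Every other vertex lies in $O(\log n)$ cells, and after the split all of them avoid the class of $h$ at $r_0$. ∎

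*Proof of Theorem 3.3.* Put $\alpha=\varepsilon_0/8$ and $\beta_i=n^{1-i\alpha}$ for $i=1,2,3$. Preprocess, in parallel, all maximal classes of size at most $\beta_1$. They are disjoint. We settle a cell $Y$, starting with $V$, as follows.

- **Large cells, $|Y|>\beta_1$.** Follow the plan of Lemma 5.4. On reaching the core, follow its plan from Lemma 5.3. Recurse on members larger than $\beta_2$, and batch the others.
- **Medium cells, $\beta_2<|Y|\le\beta_1$.** Follow the plan of Lemma 5.3. Each member lies in a class contained in $Y$, hence in a preprocessed class. Settle members larger than $\beta_3$ by a query to that class, and batch the others.

To *batch* the members of size at most $\beta$, merge consecutive ones greedily into groups of size at most $2\beta$. Preprocess all groups of the plan in parallel as soon as the plan is known. Settle each group by one query when its turn comes. Correctness follows from Theorem 3.2 and the definition of a plan.

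Let $R(x)$ bound the number of calls containing a given vertex below a cell of size at most $x$. Lemma 5.4 gives
$$R(x)\le1+\max\{R((1-1/K)x),\ O(\log n)\,R(x/K)\}.$$
Hence $R(n)\le O(K\log n)\,(\log n)^{O(\log n/\log K)}=n^{o(1)}$, and the total work is $m^{1+o(1)}$.

The cells of all calls have total size $n^{1+o(1)}$. Up to $n^{o(1)}$ factors, the span therefore consists of the following terms.

| Task | Number | Span of each |
|---|---|---|
| Initial preprocessing | $1$ | $\beta_1$ |
| Planning and batching a large cell | $n/\beta_1$ | $\beta_2$ |
| Planning and batching a medium cell | $n/\beta_2$ | $\beta_3$ |
| Query | $n/\beta_3$ | $n^{1-\varepsilon_0/2}$ |

Each row contributes $n^{1-\alpha}$. The theorem holds with $\varepsilon=\varepsilon_0/9$. ∎

### 5.4 Comparisons and Discussion

Compared with the main theorem of [DGSZ21], Theorem 3.3 replaces the factor $k_n$ in the work by $n^{o(1)}$. Its span is sublinear without any assumption on hop distances or edge directions. It uses a different algorithm, and $\rho$-stepping retains the smaller span on graphs with small $k_n$.

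At span $n^{1-\varepsilon}$, the bound of [HLLZ26] is $m^{1+o(1)}+n^{1+2\varepsilon+o(1)}$ work. Theorem 3.3 removes the second term. Their algorithm is deterministic, and it gives smaller span on denser graphs or when more work is allowed.

Our $\varepsilon$ is tiny and unoptimized, and we make no claim of practical efficiency. We do not reach $\tilde O(m)$ work, or the $n^{1/2+o(1)}$ span known for integer weights.

## 6 Related Work on Parallel SSSP

**Real weights.** The tradeoffs of [SS99, KNS26, HLLZ26] simulate many steps of Dijkstra's algorithm at once using lists of nearby vertices. At the other extreme, Lifshitz [Lif26] computes all-pairs distances in $\tilde O(mn)$ work and polylogarithmic span.

**Integer weights.** We use [CF23, RHMGZ23] as a black box. Smaller span on non-sparse graphs is obtained in [ABPS26].

**Origins of the techniques.** Measuring progress by the vertices related to a path comes from the shortcut and hopset constructions of [Fin18, JLS19, CFR20]. Our detour sets play the role of their bridges. The potentials $\phi^\pm$ are landmark bounds, as in [GH05]. The levels in Section 4 adapt [TZ05], and the weight rounding follows [KS97]. The class tree is related to the component hierarchy of [Hag00].
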